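\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cQ}{\mathcal{Q}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainth}{Theorem}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Myrberg and Brjuno]{Myrberg and Brjuno on the size of polynomial Siegel disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Yoccoz and of Buff and Ch\'eritat, the Siegel disk of $e^{2\pi i\theta}z+z^2$ has conformal radius comparable to $e^{-Y(\theta)}$, where $Y$ is the Brjuno sum. Buff and Ch\'eritat conjectured that for every polynomial of degree $d$, the conformal radius, divided by the distance from the center to the critical set, is at most $C_de^{-Y(\theta)/(d-1)}$. We prove this conjecture. We also prove that the bound is attained, up to a constant depending only on $d$, for every Brjuno number $\theta$. As an application, every Cremer fixed point of a polynomial has small cycles.
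\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We start from a classical formula of covering theory, in which $G_V$ is the positive Green function of a domain $V$.

\begin{theorem}[Myrberg's formula, cf.\ \cite{Myrberg33}]\label{th:Myrberg}
Let $F:V\to W$ be a proper holomorphic map between bounded simply connected domains in $\bC$. Then for every $a\in W$,
\begin{gather*}
G_W(F(\cdot),a)=\sum_{y\in F^{-1}(a)}\deg_yF\cdot G_V(\cdot,y)\quad\text{on }V.
\end{gather*}
\end{theorem}

Drasin--Okuyama \cite{DO07} and Okuyama \cite{Okuyama26} combine this formula with an inequality of Selberg to estimate how close an iterate $f^n$ of a rational function can be to a constant or to the identity. Their scheme is to count the critical points met along a pullback, to bound the number of solutions of $f^n=a$ or $f^n=\Id$ where the two sides are close, and to let that number control the proximity. For the target $\Id$, the bound on the number of solutions in \cite{Okuyama26} comes from a hypothesis on $f$.

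Here we carry this scheme over to a small divisor problem. If $p_n/q_n$ is a convergent of the rotation number of a Siegel disk, then the $q_n$-th iterate is about $1/q_{n+1}$-close to the identity in the disk. A sharp bound on the valence of $f^{q_n}-\Id$ limits the size of the region where this can happen. We keep Myrberg's formula and the counting of critical points, but we do not need Selberg's inequality.

\begin{notation}
Set $\bD(s):=\{|z|<s\}$ and $\bD:=\bD(1)$. For an irrational $\theta$ with convergents $p_n/q_n$, $n\ge0$, set
\begin{gather*}
\lambda:=e^{2\pi i\theta}\quad\text{and}\quad Y(\theta):=\sum_{n\ge0}\frac{\log q_{n+1}}{q_n}\in(0,+\infty].
\end{gather*}
The number $\theta$ is a Brjuno number if $Y(\theta)<+\infty$. Yoccoz's Brjuno function differs from $Y$ by a bounded amount \cite{Yoccoz95}, so either may be used below.

Let $P(z)=\lambda z+O(z^2)$ be a polynomial of degree more than one. We write $r(P)$ for the conformal radius at $0$ of its Siegel disk, with $r(P):=0$ if $P$ is not linearizable at $0$. We also set
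\begin{gather*}
\varrho(P):=\min\{|c|:P'(c)=0\}\quad\text{and}\quad N(P):=\#\bigl(\{P(c):P'(c)=0\}\setminus\{0\}\bigr),
\end{gather*}
so that $1\le N(P)\le\deg P-1$.
\end{notation}

\subsection{The upper bound}
Our first result is the conjecture of Buff and Ch\'eritat \cite{BC11} (see also \cite[Conjecture 4]{BCR26}), in a slightly stronger form.

\begin{mainth}\label{th:upper}
For every $d>1$ there is $C_d>0$ such that for every irrational $\theta$ and every polynomial $P(z)=e^{2\pi i\theta}z+O(z^2)$ of degree $d$,
\begin{gather}
\log\frac{r(P)}{\varrho(P)}\le-\frac{Y(\theta)}{N(P)}+C_d\le-\frac{Y(\theta)}{d-1}+C_d.\label{eq:upper}
\end{gather}
\end{mainth}

If $P$ is monic, then $\varrho(P)\le1$, and the same bound holds for $\log r(P)$.

Yoccoz \cite{Yoccoz95} proved that the left hand side of \eqref{eq:upper} is at least $-Y(\theta)-C_d$, and that a quadratic polynomial is not linearizable when $Y(\theta)=+\infty$. The case $d=2$ of Theorem \ref{th:upper} is due to Buff and Ch\'eritat \cite{BC04}. In \cite{BC11} they treated some special families of higher degree, including the unicritical one, and showed that the factor $1/(d-1)$ cannot be omitted for $\lambda(z+z^d)$.

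When $Y(\theta)=+\infty$, \eqref{eq:upper} says that $r(P)=0$. This is Douady's conjecture for polynomials. After partial results (see Geyer \cite{Geyer15} and the references there), it was recently proved by Dudko, Luo and Zhang \cite{DLZ26}. They use a reduction by Buff, Ch\'eritat and Roesch \cite{BCR26} to polynomials having all their critical points on the Siegel boundary, and establish pseudo-Siegel a priori bounds for these. Their estimate at each renormalization level contains an undetermined multiplicative constant, so it does not give \eqref{eq:upper}. Our proof is independent of these two papers.

\subsection{The largest Siegel disk of a given rotation number}
Our second result says that Theorem \ref{th:upper} is sharp at each single rotation number.

\begin{mainth}\label{th:lower}
For every $d>1$ there is $C_d>0$ such that for every Brjuno number $\theta$, some polynomial $P(z)=e^{2\pi i\theta}z+O(z^2)$ of degree $d$ satisfies
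\begin{gather*}
\log\frac{r(P)}{\varrho(P)}\ge-\frac{Y(\theta)}{d-1}-C_d.
\end{gather*}
\end{mainth}

Hence the quadratic theorem of Yoccoz and Buff--Ch\'eritat extends to every degree as
\begin{gather*}
\sup_{\deg P=d,\ P'(0)=e^{2\pi i\theta}}\log\frac{r(P)}{\varrho(P)}=-\frac{Y(\theta)}{d-1}+O(1),\quad\text{uniformly in }\theta.
\end{gather*}

\begin{remark}
Several ideas below come from earlier work. Charging one loss of conformal radius to each convergent is the strategy of \cite{Yoccoz95,BC04}. Lemma \ref{th:valence} is a quantitative form of Fatou's bound on the number of cycles of petals, and its proof follows Epstein's use of Thurston's contraction principle for quadratic differentials with invariant polar parts \cite{Epstein99}. For cubic polynomials and bounded type $\theta$, Ch\'eritat \cite{Cheritat20} related the potential $-\log r$ to the degenerate parabolic parameters at $p_n/q_n$. Section \ref{sec:lower} takes the same point of view.
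\end{remark}

Section \ref{sec:upper} contains a two-sided estimate of the loss of conformal radius at each convergent (Proposition \ref{th:step}), from which Theorem \ref{th:upper} follows. In Section \ref{sec:lower} we combine that estimate with two formulas for the transfinite diameter to prove Theorem \ref{th:lower}. Section \ref{sec:cycles} is an application to Cremer points.

\section{Proof of Theorem \ref{th:upper}}\label{sec:upper}

Fix $d>1$ and an irrational $\theta$, and set $m:=d-1$. For $b\in\bC^m\setminus\{0\}$, let
\begin{gather*}
P_b(z):=\lambda\int_0^z\prod_{j=1}^m(1-b_j\zeta)\,\rd\zeta,\qquad\|b\|:=\max_j|b_j|=\frac1{\varrho(P_b)}.
\end{gather*}
These are all the polynomials $\lambda z+O(z^2)$ of degree between $2$ and $d$. We call a function $u$ \emph{log-homogeneous} if $u(sb)=u(b)+\log|s|$ for $s\in\bC\setminus\{0\}$. Since $P_{sb}(z)=P_b(sz)/s$, the function $-\log r(P_b)$ is log-homogeneous.

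For each $n$ there is a unique formal series $H(w)=we^{\Gamma(w)}$ such that $\Gamma$ has no monomial of exponent divisible by $q_n$ and
\begin{gather}
H^{-1}\circ P_b\circ H(w)=\lambda w\exp\Bigl(\sum_{j\ge1}A_{n,j}(b)w^{jq_n}\Bigr).\label{eq:formal}
\end{gather}
Indeed, take logarithms in the conjugacy equation. The coefficient of $w^l$ determines $(\lambda^l-1)\Gamma_l$ if $q_n\nmid l$, and $A_{n,l/q_n}$ otherwise, as a polynomial in $b$ and in the coefficients of lower order. The same uniqueness holds for jets of any finite order. By scaling, $A_{n,j}$ is a homogeneous polynomial of degree $jq_n$. Set
\begin{gather*}
v_{n,j}:=\frac{\log|A_{n,j}|}{jq_n}\quad\text{and}\quad y_n:=\frac{\log q_{n+1}}{q_n}.
\end{gather*}

Let $L_*$ be a large integer depending only on $d$, and set
\begin{gather*}
L_n:=q_n+L_*\quad\text{and}\quad\delta_n:=L_n^{19/20}/q_n.
\end{gather*}
The $q_n$ grow at least like the Fibonacci numbers, so $\sum_n\delta_n$ is bounded in terms of $L_*$. We call $n$ \emph{resonant} if $y_n\ge\delta_n$. In this section, $C$ and the constants in $O(\cdot)$ depend only on $d$, and not on $L_*$. We use without mention that $L_*$ is large compared with them.

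\begin{proposition}\label{th:step}
There are real valued log-homogeneous functions $u_0\le u_1\le\cdots$ on $\bC^m\setminus\{0\}$ with the following properties.
\begin{enumerate}
\item[(i)] $u_0(b)=\log\|b\|+O(\log L_0)$, and $\lim_nu_n(b)=-\log r(P_b)$.
\item[(ii)] If $n$ is not resonant, then $u_{n+1}-u_n\le C\delta_n$.
\item[(iii)] If $n$ is resonant and $N$ is an integer with $N(P_b)\le N\le m$, then
\begin{align}
u_n(b)&=\max_{1\le j\le N}v_{n,j}(b)+O(\delta_n),\label{eq:before}\\
u_{n+1}(b)&=\max_{1\le j\le N}\Bigl(v_{n,j}(b)+\frac{y_n}j\Bigr)+O(\delta_n).\label{eq:after}
\end{align}
\end{enumerate}
\end{proposition}

\subsection{The pullbacks of a disk}
It is enough to define and study $u_n$ at one point of each line through $0$. If $\|b\|=1$, there is $R\ge1$ with $|P_b|>R$ on $\{|z|=R/2\}$. This condition is open in $b$ and does not involve $\lambda$, so by compactness we can take $R\le C$. Replacing $b$ with $Rb$, we assume that
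\begin{gather*}
1\le\|b\|\le C\quad\text{and}\quad|P_b|>1\text{ on }\{|z|=1/2\}.
\end{gather*}
Let $U\Subset\bD(1/2)$ be the component of $P_b^{-1}(\bD)$ containing $0$, and let $f:U\to\bD$ be the restriction of $P_b$, which is proper. Set $V_k:=f^{-k}(\bD)$, and let $\Omega_k$ be the component of $V_k$ containing $0$. Then $\Omega_k$ is simply connected, $\Omega_{k+1}\Subset\Omega_k$, and $f:\Omega_{k+1}\to\Omega_k$ is proper. Let $\pi_k:\bD\to\Omega_k$ be the Riemann map with $\pi_k(0)=0$ and $\pi_k'(0)>0$, and set
\begin{gather*}
\ell_k:=\log\pi_k'(0),\qquad\epsilon_k:=\ell_k-\ell_{k+1}>0.
\end{gather*}

A closed invariant subdisk of the Siegel disk which lies in $\overline{\bD(1/2)}$ cannot meet $\{|z|=1/2\}$. So the Siegel disk, if any, lies in $\bD(1/2)$, and hence in every $\Omega_k$. Conversely, if $\ell_k$ is bounded below, then a limit of the $\pi_k$ is univalent, and the iterates of $f$ are bounded on its image. Therefore $\ell_k\to\log r(P_b)$.

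Since $|f(z)|\le|z|+C|z|^2$, we have $\bD(1/(Ck))\subset\Omega_k$, so $-\ell_k\le\log k+C$ for $k\ge1$. It follows that
\begin{gather*}
k_n:=\min\{k:\epsilon_k\le L_n^{-3/2}\}
\end{gather*}
exists and satisfies
\begin{gather}
k_n\le L_n^2\quad\text{and}\quad0\le-\ell_{k_n}\le3\log L_n.\label{eq:apriori}
\end{gather}
The sequence $(k_n)$ is nondecreasing and tends to $\infty$. We define $u_n(b):=-\ell_{k_n}$, and (i) holds.

From now on we fix $n$ and write
\begin{gather*}
p/q:=p_n/q_n,\quad Q:=q_{n+1},\quad\omega:=q\theta-p,\quad L:=L_n,\quad k:=k_n,\quad t:=L^{9/10}/q.
\end{gather*}
Then $1/(2Q)\le|\omega|\le1/Q$, $L^{-1/10}\le t\le\delta_n$, and $(1-e^{-t})^{-1}\le2L^{1/10}$. If $n$ is resonant, then
\begin{gather}
|\omega|\le Q^{-1}\le\exp(-L^{19/20}).\label{eq:resonant}
\end{gather}

We first count the critical points met along the pullback, weighted by the Green function.

\begin{lemma}\label{th:count}
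Summing over the zeros $z\in\Omega_k$ of $(f^k)'$ with multiplicity, we have
\begin{gather*}
\sum_zG_{\Omega_k}(0,z)\le CL^{3/4}\log L.
\end{gather*}
\end{lemma}

\begin{proof}
By the chain rule and Theorem \ref{th:Myrberg} for $f^{k-l}:\Omega_k\to\Omega_l$, the sum equals
$\sum_{l=1}^k\sum_cG_{\Omega_l}(0,c)$,
where $c$ runs over the at most $m$ zeros of $f'$ in $\Omega_l$. If a self-map $\chi$ of $\bD$ fixes $0$ and $\chi'(\xi)=0$, then $|\chi'(0)|\le2|\xi|/(1+|\xi|^2)$ by the Landau--Dieudonn\'e theorem. For $\chi=\pi_{l-1}^{-1}\circ f\circ\pi_l$, this reads $\cosh G_{\Omega_l}(0,c)\le e^{\epsilon_{l-1}}$. As $\epsilon_{l-1}>L^{-3/2}$ for $l\le k$, we get
\begin{gather*}
G_{\Omega_l}(0,c)\le\epsilon_{l-1}+\sqrt{2\epsilon_{l-1}}\le3L^{3/4}\epsilon_{l-1}.
\end{gather*}
Finally, $\sum_{l=1}^k\epsilon_{l-1}=-\ell_k\le3\log L$.
\end{proof}

\subsection{A chart of almost full size}
Let $\chi$ be a self-map of $\bD$ with $\chi(0)=0$ and $|\chi'(0)|\ge e^{-\epsilon}$. The Schwarz--Pick lemma for $\chi(w)/w$ gives
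\begin{gather}
|\chi(w)/w-\chi'(0)|\le\frac{2\epsilon}{1-|w|}.\label{eq:SP}
\end{gather}
Suppose that $\epsilon_l\le L^{-3/2}$. We apply \eqref{eq:SP} on $\bD(e^{-t})$ to $\pi_l^{-1}\circ\pi_{l+1}$ and to $\pi_l^{-1}\circ f\circ\pi_{l+1}$, and invert the first map. This yields
\begin{gather}
f\circ\pi_{l+1}(w)=\pi_{l+1}\bigl(\lambda we^{g_0(w)}\bigr)\text{ on }\bD(e^{-2t}),\quad g_0(0)=0,\quad|g_0|\le CL^{1/10}\epsilon_l.\label{eq:rotation}
\end{gather}

\begin{lemma}\label{th:chart}
There is a univalent function $h$ on $\bD(e^t)$ with $e^{-Ct}\le|h(w)/w|\le e^{-2t}$ such that $S:=\pi_{k+1}\circ h$ satisfies $f\circ S=S\circ\hat f$ on $\bD$, where
\begin{gather*}
\hat f(w)=\lambda we^{g(w)}\quad\text{and}\quad|g(w)|\le L^{-100}|w|^q.
\end{gather*}
If $n$ is resonant, we can also arrange that for every $N\le m$,
\begin{gather}
\Bigl|g(w)-\sum_{j=1}^N\alpha_jw^{jq}\Bigr|\le C|w|^{(N+1)q}\text{ on }\bD,\quad\text{where }\alpha_j:=A_{n,j}(b)S'(0)^{jq}.\label{eq:normal}
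\end{gather}
\end{lemma}

\begin{proof}
Take $g_0$ from \eqref{eq:rotation} with $l=k$, so that $|g_0|\le CL^{-7/5}$. For a power series $\gamma=\sum\gamma_lw^l$, consider the submultiplicative norms $\|\gamma\|_s:=\sum|\gamma_l|e^{-lst}$. Cauchy's estimates give $\|g_0\|_3\le CL^{-13/10}$ and $\|wg_0'\|_3\le CL^{-6/5}$. If $\|\gamma\|_4,\|\tilde\gamma\|_4\le t$, then
\begin{gather*}
\|g_0(we^\gamma)\|_4\le\|g_0\|_3\quad\text{and}\quad\|g_0(we^\gamma)-g_0(we^{\tilde\gamma})\|_4\le\|wg_0'\|_3\|\gamma-\tilde\gamma\|_4.
\end{gather*}
Moreover $|\lambda^l-1|\ge1/q$ for $0<l<q$. By the contraction principle, the equation
\begin{gather*}
\gamma(\lambda w)-\gamma(w)\equiv g_0(we^{\gamma(w)})\pmod{w^q}
\end{gather*}
has a polynomial solution of degree less than $q$ with $\gamma(0)=0$ and $\|\gamma\|_4\le CL^{-3/10}$. On $\bD(e^{-5t})$ we have $|w\gamma'|\le CL^{-1/5}$, so $we^\gamma$ is univalent there. After this change of variable, the map has the form $\lambda we^g$ on $\bD(e^{-6t})$, where $|g|\le1$ and $g$ vanishes to order at least $q$.

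If $n$ is resonant, we make $m+1$ further changes of variable. Each is $we^\gamma$ or its inverse, where $\gamma$ is a polynomial of degree less than $dq$ which vanishes to order at least $q$ and is bounded by $L^C$ on the current disk. After multiplying the radius by $e^{-t}$, we have $|\gamma|+|w\gamma'|\le L^C\exp(-L^{9/10})$. So each change is univalent, and preserves the stated properties of $g$ at the cost of a factor $e^{-Ct}$ in the radius.

By \eqref{eq:resonant}, $|\lambda^l-1|\ge1/q$ for all $0<l<dq$ not divisible by $q$. For $j=1,\ldots,m$ in turn, choose $\gamma$ so that $\gamma(\lambda w)-\gamma(w)$ is the sum of the terms of $g$ with exponent strictly between $jq$ and $(j+1)q$. Conjugation by $we^\gamma$ removes these terms. It changes nothing else modulo $w^{(j+1)q}$, because $g$ and $\gamma$ vanish to orders at least $q$ and $jq$. After these $m$ steps, all the exponents less than $dq$ occurring in $g$ are divisible by $q$.

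Let $S$ be the chart obtained so far. The function $\log(S(w)/(S'(0)w))$ is $O(\log L)$ by Koebe's theorem. Let $\gamma$ be the sum of its terms whose exponents are divisible by $q$ and less than $dq$, and replace $S$ with $S\circ(we^\gamma)^{-1}$. Since $we^\gamma$ commutes with the rotation of order $q$, the form of $g$ is preserved, and now $\log(S(w)/(S'(0)w))$ has no such term. By the uniqueness in \eqref{eq:formal}, $g\equiv\sum_{j=1}^m\alpha_jw^{jq}$ modulo $w^{dq}$.

In both cases, we finally multiply the radius by $e^{-t}$ and rescale it to $1$. The bounds on $g$ then follow from Schwarz's lemma.
\end{proof}

We note that $S(\bD)\subset\Omega_{k+1}\subset U$ and, by Koebe's theorem, that
\begin{gather}
\log|S'(0)|=-u_n(b)+O(t)\quad\text{and}\quad L^{-1}\le|wS'(w)/S(w)|\le L\text{ on }\overline\bD.\label{eq:size}
\end{gather}
Suppose that the $\hat f$-orbits starting in $\bD(\rho)$ stay in $\bD$ for $L_{n+1}^2$ steps. Then $S(\bD(\rho))\subset\Omega_{k_{n+1}}$ by \eqref{eq:apriori}, so that
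\begin{gather}
u_{n+1}(b)\le-\log|S'(0)|-\log\rho.\label{eq:stay}
\end{gather}

\begin{proof}[Proof of Proposition \ref{th:step}\,(ii)]
Let $\rho^q=L_{n+1}^{-4}$. While an orbit is in $\bD(\rho e^{1/q})$, one step changes $\log|w|$ by at most $L_{n+1}^{-4}$. So \eqref{eq:stay} applies, and $u_{n+1}-u_n\le Ct+4(\log L_{n+1})/q$. This is $O(\delta_n)$ when $n$ is not resonant.
\end{proof}

\subsection{The valence bound}
For the rest of the proof of Proposition \ref{th:step}, $n$ is resonant and $N(P_b)\le N\le m$. The next lemma is the main step. It says that the local behavior of $\hat f^q-\Id$ is governed by the first $N$ resonant terms.

\begin{lemma}\label{th:valence}
$\max_{1\le j\le N}|\alpha_j|\ge\exp(-CL^{9/10})$.
\end{lemma}

\begin{proof}
Let $K\ge2$ be a constant depending only on $d$, to be chosen at the end. The constants $C$ in this proof do not depend on $K$, and $L_*$ is large compared with $K$. Set $x:=\exp(-KL^{9/10})$ and $\rho:=x^{1/q}$, and suppose that $|\alpha_j|\le x^{N+1}$ for $1\le j\le N$. Then by \eqref{eq:resonant} and \eqref{eq:normal},
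\begin{gather}
\hat f(w)=e^{2\pi ip/q}w\bigl(1+O(x^{N+1})\bigr)\quad\text{on }\bD(\rho e^{3/q}).\label{eq:periodic}
\end{gather}

\emph{Step 1: an almost invariant quadratic differential.}
We identify a quadratic differential with its coefficient in the coordinate $z$, and write $|\phi|$ for the associated area form. The push-forward $f_*\phi$ is the sum of the pullbacks of $\phi|_U$ under the inverse branches of $f$. It satisfies
\begin{gather}
\int_X|f_*\phi|\le\int_{f^{-1}(X)}|\phi|\quad\text{for every Borel set }X\subset\bD.\label{eq:contraction}
\end{gather}
Let $\cQ_0$ be the Banach space of integrable holomorphic quadratic differentials on $\bD\setminus\{0\}$. Let $\cQ_1$ be the same space for $\bD$ minus $0$ and the critical values of $f$. Integrable singularities are at most simple poles, so $\cQ_0$ has codimension at most $N$ in $\cQ_1$. The operator $f_*:\cQ_0\to\cQ_1$ is compact because $U\Subset\bD$, and $\Id-f_*$ is injective by \eqref{eq:contraction} with $X=\bD$. By the invariance of the Fredholm index, $(\Id-f_*)\cQ_0$ has codimension at most $N$ in $\cQ_1$.

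For $\chi$ meromorphic near $0$, let $[\chi]$ be the sum of the terms of order at most $-2$ in its Laurent series in $z$. Suppose that $\chi$ is holomorphic on $S(\overline{\bD(\rho)})\setminus\{0\}$, and that $|\chi|\le M|\rd w/w|^2$ on $\{|w|=\rho\}$, where $z=S(w)$. Then for $z\notin S(\bD(\rho e^{1/(2q)}))$,
\begin{gather}
\bigl|[\chi](z)\bigr|=\biggl|\frac1{2\pi i}\int_{S(\{|w|=\rho\})}\frac{\zeta\chi(\zeta)}{z(z-\zeta)}\rd\zeta\biggr|\le\frac{L^CM}{|z|^2},\label{eq:polar}
\end{gather}
by \eqref{eq:size} and because $|z-\zeta|\ge L^{-C}|z|$ by the one-quarter theorem.

For $0\le j\le N$, let $\chi_j:=w^{-jq}(\rd w/w)^2$ and $e_j:=[\chi_j-(\hat f^{-1})^*\chi_j]$. Then
\begin{gather*}
[\chi_j]-f_*[\chi_j]-e_j\in\cQ_1,
\end{gather*}
since only the inverse branch fixing $0$ contributes a non-integrable singularity to $f_*[\chi_j]$. These are $N+1$ elements of $\cQ_1$. Hence there are $a_0,\ldots,a_N$ with $\max_j|a_j|=1$ and $\psi\in\cQ_0$ such that
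\begin{gather*}
\phi:=\sum_ja_j[\chi_j]+\psi\quad\text{satisfies}\quad\phi-f_*\phi=\sum_ja_je_j.
\end{gather*}
On $\{|w|=\rho\}$ we have $|\chi_j|\le x^{-N}|\rd w/w|^2$. By \eqref{eq:periodic} and Cauchy's estimate, we also have $|\chi_j-(\hat f^{-1})^*\chi_j|\le Cqx|\rd w/w|^2$ there. So outside $S(\bD(\rho e^{1/(2q)}))$, \eqref{eq:polar} gives
\begin{gather}
\bigl|[\chi_j](z)\bigr|\le L^Cx^{-N}|z|^{-2}\quad\text{and}\quad|e_j(z)|\le L^Cx|z|^{-2}.\label{eq:defect}
\end{gather}

\emph{Step 2: $\phi$ has little mass where points escape.}
Let $D:=S(\bD(\rho e^{1/q}))$. By the one-quarter theorem, \eqref{eq:apriori} and \eqref{eq:size}, the integral of $|z|^{-2}$ over $\bD\setminus D$ is at most $L^2$. For $0\le l\le k$, apply \eqref{eq:contraction} with $X=V_l\setminus D$. Together with \eqref{eq:defect}, this gives
\begin{gather*}
\int_{V_l\setminus D}|\phi|\le\int_{V_{l+1}\setminus f^{-1}(D)}|\phi|+L^Cx.
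\end{gather*}
Since $D\subset V_{l+1}\subset V_l$, it follows that
\begin{gather}
M_l:=\int_{V_l\setminus V_{l+1}}|\phi|\le\int_{D\setminus f^{-1}(D)}|\phi|+L^Cx.\label{eq:mass}
\end{gather}
On $\{|z|=3/4\}$ we have $|\phi(z)|\le CM_0$ by the mean value inequality. By \eqref{eq:defect} and the maximum principle, $|z\psi(z)|\le CM_0+L^Cx^{-N}$ on $\bD(3/4)$. By \eqref{eq:periodic}, the set $D\setminus f^{-1}(D)$ lies in an annulus $\log|w|=\log\rho+1/q+O(x^{N+1})$. So the integral on the right of \eqref{eq:mass} is at most $L^Cx^{N+1}(M_0+x^{-N})$. Taking $l=0$ gives $M_0\le L^Cx$, and then taking $l=k$ gives
\begin{gather}
M_k\le L^Cx.\label{eq:leak}
\end{gather}

\emph{Step 3: $\phi$ is small in the chart.}
Let $\Theta:=\phi/((f^k)')^2$. For $s\in(1/2,1)$, let $\Omega(s)$ be the component of $f^{-k}(\bD(s))$ containing $0$. Then $\Omega_{k+1}\subset\Omega(s)\subset\Omega_k$ and $\partial\Omega(s)\subset V_k\setminus V_{k+1}$. By the coarea formula,
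\begin{gather*}
\int_{1/2}^1\rd s\int_{\partial\Omega(s)}|\Theta||\rd f^k|\le M_k.
\end{gather*}
Fix $s$ for which the inner integral is at most $3M_k$ and $\{|z|=s\}$ contains no critical value of $f^k$. Let $\sigma:\bD\to\Omega(s)$ be a Riemann map fixing $0$. Then $B:=f^k\circ\sigma/s$ is a finite Blaschke product fixing $0$, so $|B'|\ge1$ on $\partial\bD$. From this and \eqref{eq:leak}, and from Jensen's formula and Lemma \ref{th:count}, we get respectively
\begin{gather*}
\int_{\partial\bD}|\Theta\circ\sigma|\frac{|\rd\xi|}{2\pi}\le L^Cx\quad\text{and}\quad\int_{\partial\bD}\log|B'|\frac{|\rd\xi|}{2\pi}\le CL^{3/4}\log L.
\end{gather*}
Write $\sigma^*\phi=\Psi(\xi)\xi^{-Nq-2}\rd\xi^2$. The function $\Psi$ is holomorphic on $\overline\bD$, and $|\Psi|\le|\Theta\circ\sigma||B'|^2$ on $\partial\bD$. For $|\xi|\le e^{-t}$ the Poisson kernel is at most $4L^{1/10}$. Using the subharmonicity of $\log|\Psi|$, the concavity of $\log$, and $\log|B'|\ge0$ on $\partial\bD$, we obtain
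\begin{gather*}
\log|\Psi(\xi)|\le\log(L^Cx)+CL^{17/20}\log L\quad\text{for }|\xi|\le e^{-t}.
\end{gather*}

Let $|w|=1$ and $\xi=\sigma^{-1}\circ S(w)$. Lemma \ref{th:chart}, and \eqref{eq:SP} for $\sigma^{-1}\circ\pi_{k+1}$ with $\epsilon=\epsilon_k$, show that $e^{-Ct}\le|\xi|\le e^{-t}$. Also $|\rd\xi/\rd w|\le L$ by Cauchy's estimate. Since $qt=L^{9/10}$, we conclude that
\begin{gather*}
|S^*\phi|\le x\exp(CL^{9/10})|\rd w|^2\quad\text{on }\{|w|=1\}.
\end{gather*}
But $\phi-\sum_ja_j\chi_j$ has at most a simple pole at $0$, so each $a_j$ is a Laurent coefficient of $S^*\phi$. Therefore $1\le\exp((C-K)L^{9/10})$, which is false if we choose $K>C$.
\end{proof}

\subsection{The loss at a resonant convergent}

\begin{proof}[Proof of Proposition \ref{th:step}\,(iii)]
By the definition of $\alpha_j$,
\begin{gather}
\frac{\log|\alpha_j|}{jq}=v_{n,j}(b)+\log|S'(0)|.\label{eq:alpha}
\end{gather}
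Since $|\alpha_j|\le1$, Lemma \ref{th:valence} and \eqref{eq:size} give \eqref{eq:before}.

Set $\mu(\rho):=\max_{1\le j\le N}|\alpha_j|\rho^{jq}$, and define $\rho_\pm$ by $\mu(\rho_\pm)=L^{\pm10}|\omega|$. By \eqref{eq:alpha},
\begin{gather}
-\log|S'(0)|-\log\rho_\pm=\max_{1\le j\le N}\Bigl(v_{n,j}(b)+\frac{y_n}j\Bigr)+O(t).\label{eq:rho}
\end{gather}
So \eqref{eq:after} will follow once we show that
\begin{gather}
-\log\rho_+-Ct\le u_{n+1}(b)+\log|S'(0)|\le-\log\rho_-.\label{eq:goal}
\end{gather}

By Lemma \ref{th:valence}, $\rho^{Nq}\le\mu(\rho)\exp(CL^{9/10})$ for $\rho\le1$. If $\mu(\rho)\le|\omega|^{1/2}$, then this and \eqref{eq:resonant} give $\rho<1$ and $\rho^{(N+1)q}\le\mu(\rho)$, so that $|g|\le C\mu(\rho)$ on $\bD(\rho)$ by \eqref{eq:normal}.

Now let $\rho=\rho_\pm$ and $\mu=\mu(\rho)$. Then $|g|\le C\mu$ on $\bD(\rho e^{5/q})$, and $|wg'|\le Cq\mu$ on $\bD(\rho e^{4/q})$. On $\bD(\rho e^{3/q})$ we therefore have $\hat f^l(w)=e^{2\pi ilp/q}w(1+O(q\mu+|\omega|))$ for $0\le l\le q$, and $\hat f^q(w)=we^{F(w)}$, where
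\begin{gather}
F(w)=2\pi i\omega+\sum_{l=0}^{q-1}g(\hat f^l(w))=2\pi i\omega+\sum_{l=0}^{q-1}g(e^{2\pi il/q}w)+O(L^{13}|\omega|\mu).\label{eq:F}
\end{gather}

\emph{The second inequality in \eqref{eq:goal}.}
On $\bD(\rho_-e^{3/q})$ we have $F=2\pi i\omega(1+O(L^{-9}))$, and $F(0)=2\pi i\omega$. So
\begin{gather*}
J(w):=\log|w|+\operatorname{Re}\int_0^w\Bigl(\frac{2\pi i\omega}{F(\zeta)}-1\Bigr)\frac{\rd\zeta}\zeta=\log|w|+O(L^{-9}).
\end{gather*}
Let $|w|\le\rho_-e^{1/q}$. Along the path $s\mapsto we^{sF(w)}$, $0\le s\le1$, Cauchy's estimate gives $F=F(w)(1+O(L^{-8}|\omega|))$. As $\omega$ is real,
\begin{gather*}
J(\hat f^q(w))-J(w)=\operatorname{Re}\int_0^1\frac{2\pi i\omega F(w)}{F(we^{sF(w)})}\rd s=O(L^{-8}\omega^2).
\end{gather*}
Hence the $\hat f^q$-orbits starting in $\bD(\rho_-)$ stay in $\bD(\rho_-e^{1/q})$ for $4Q^2\ge L_{n+1}^2$ steps, and the intermediate iterates of $\hat f$ stay in $\bD$. So \eqref{eq:stay} holds with $\rho=\rho_-$.

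\emph{The first inequality in \eqref{eq:goal}.}
The coefficient of $w^{jq}$ in the last sum in \eqref{eq:F} is $q\alpha_j$. By Cauchy's estimate,
\begin{gather}
\sup_{\bD(\rho_+)}|F|\ge L^{10}|\omega|/2.\label{eq:large}
\end{gather}
Let $\tilde\pi:=\pi_{k_{n+1}+1}$. By \eqref{eq:rotation}, the map $\tilde f:=\tilde\pi^{-1}\circ f\circ\tilde\pi$ is $\lambda w(1+O(L^{1/10}Q^{-3/2}))$ on $\bD(e^{-2t})$. Hence
\begin{gather}
\tilde f^l(w)=e^{2\pi ilp/q}w(1+O(|\omega|))\quad\text{on }\bD(e^{-3t}),\ 0\le l\le q.\label{eq:inner}
\end{gather}
Since $\pi_{k+1}^{-1}\circ\tilde\pi$ is a self-map of $\bD$ fixing $0$, Lemma \ref{th:chart} gives a constant $C'\ge3$, depending only on $d$, such that $\iota:=S^{-1}\circ\tilde\pi$ maps $\bD(e^{-C't})$ univalently into $\bD$. It conjugates $\tilde f$ to $\hat f$, and $|w\iota'/\iota|\le CL^{1/10}$ on $\bD(e^{-(C'+1)t})$. Set $D':=\bD(e^{-(C'+2)t})$. By \eqref{eq:inner} with $l=q$,
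\begin{gather}
|F|\le CL^{1/10}|\omega|\quad\text{on }\iota(D').\label{eq:small}
\end{gather}

The domain $\iota(D')$ is almost round. Indeed, choose $w_0\in\partial D'$ with $|\iota(w_0)|\ge|\iota'(0)w_0|$. Along the points $\tilde f^l(w_0)$, $0\le l<q$, the function $\log|\iota|$ varies by at most $qL^{-100}$. By \eqref{eq:inner}, each point of $\partial D'$ is within $C/q$ of one of them in the coordinate $\log w$. Since $L^{1/10}/q\le t$, we get $|\iota|\ge e^{-Ct}|\iota'(0)|$ on $\partial D'$.

So $\iota(D')\supset\bD(e^{-Ct}|\iota'(0)|)$. Comparing \eqref{eq:large} with \eqref{eq:small}, we find that $e^{-Ct}|\iota'(0)|\le\rho_+$. As $\log|\iota'(0)|=-u_{n+1}(b)-\log|S'(0)|+O(t)$, this is the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:upper}]
Write $P=P_b$ and $N=N(P)$. For every $n$,
\begin{gather*}
u_{n+1}(b)-u_n(b)\ge\frac{y_n}N-C\delta_n.
\end{gather*}
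This follows from \eqref{eq:before} and \eqref{eq:after} if $n$ is resonant, and from $y_n<\delta_n$ otherwise. Summing over $n$ and using Proposition \ref{th:step}\,(i), we get
\begin{gather*}
-\log r(P)\ge\log\|b\|+\frac{Y(\theta)}N-C\log L_0-C\sum_n\delta_n.
\end{gather*}
The last two terms are bounded in terms of $d$, and $\|b\|=1/\varrho(P)$.
\end{proof}

\section{Proof of Theorem \ref{th:lower}}\label{sec:lower}

From now on $L_*$ is fixed, and constants may depend on it. In view of Proposition \ref{th:step}, we look for a single $b$ at which the index $j=m$ dominates for all the resonant $n$ at once. We find it by averaging.

Let $\mathcal L_m$ be the class of continuous, plurisubharmonic, log-homogeneous real functions on $\bC^m\setminus\{0\}$. For $v\in\mathcal L_m$, the compact set $K_v:=\{v\le0\}\cup\{0\}$ has extremal function $\max\{v,0\}$ and Robin function $v$. With $d_\infty$ the Fekete--Leja transfinite diameter, set
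\begin{gather*}
E_m(v):=-m\log d_\infty(K_v).
\end{gather*}
Recall that $d_\infty$ is monotone and homogeneous of degree one, and that for a polydisk it is the geometric mean of the radii. So
\begin{gather}
E_m(\log\|\cdot\|)=0\quad\text{and}\quad|E_m(v)-E_m(\tilde v)|\le m\sup|v-\tilde v|.\label{eq:Lipschitz}
\end{gather}
We use the following two results.

\begin{theorem}[DeMarco--Rumely \cite{DR07}]\label{th:DR}
Let $\Phi:\bC^m\to\bC^m$ be a homogeneous polynomial map of degree $D$ with $\Phi^{-1}(0)=\{0\}$. There is $c_\Phi>0$, a power of the modulus of the resultant of $\Phi$, such that $d_\infty(\Phi^{-1}(K))=c_\Phi\,d_\infty(K)^{1/D}$ for every compact set $K$.
\end{theorem}

\begin{theorem}[Rumely \cite{Rumely07}]\label{th:Rumely}
For $v\in\mathcal L_m$ and $0\le l<m$, set $v_{[l]}(\zeta):=v(0,\ldots,0,1,\zeta)$ for $\zeta\in\bC^l$. Then
\begin{gather*}
E_m(v)=\sum_{l=0}^{m-1}\int_{\bC^l}v_{[l]}\,(\rd\rd^cv_{[l]})^l,
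\end{gather*}
where $\rd\rd^c$ is normalized so that each $(\rd\rd^cv_{[l]})^l$ is a probability measure.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:lower}]
Let $Y(\theta)<+\infty$. By Proposition \ref{th:step} with $N=m$,
\begin{gather}
0\le u_{n+1}-u_n\le y_n+C\delta_n\quad\text{for every }n.\label{eq:tail}
\end{gather}
If $m=1$, the theorem follows by summation. If no index is resonant, it follows from Proposition \ref{th:step}\,(i) and (ii). So we assume that $m\ge2$ and that some index is resonant.

Let $Z:=\{b_1=0\}\cong\bC^{m-1}$, and for $v\in\mathcal L_m$ set $I(v):=E_m(v)-E_{m-1}(v|_Z)$. By Theorem \ref{th:Rumely}, $I(v)$ is an average of $v$ over $\{b_1=1\}$, so
\begin{gather}
\inf_{b_1=1}v\le I(v).\label{eq:average}
\end{gather}

For a resonant $n$, set
\begin{gather*}
v_n^-:=\max_{1\le j\le m}v_{n,j}\quad\text{and}\quad v_n^+:=\max_{1\le j\le m}\Bigl(v_{n,j}+\frac{y_n}j\Bigr).
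\end{gather*}
By \eqref{eq:before}, the polynomials $A_{n,1},\ldots,A_{n,m}$ have no common zero other than $0$, so $v_n^\pm\in\mathcal L_m$. The map $\Phi:=(A_{n,j}^{m!/j})_{j=1}^m$ is homogeneous of degree $D=m!\,q_n$. The sets $K_{v_n^-}$ and $K_{v_n^+}$ are the preimages under $\Phi$ of the unit polydisk and of the polydisk of radii $e^{-Dy_n/j}$. By Theorem \ref{th:DR},
\begin{gather}
E_m(v_n^+)-E_m(v_n^-)=\sum_{j=1}^m\frac{y_n}j.\label{eq:energy}
\end{gather}

For $b\in Z\setminus\{0\}$ we have $\deg P_b\le d-1$, so Proposition \ref{th:step}\,(iii) applies both with $N=m$ and with $N=m-1$. Hence on $Z$, dropping the index $j=m$ changes $v_n^\pm$ by $O(\delta_n)$. The same computation in dimension $m-1$, together with \eqref{eq:Lipschitz}, gives
\begin{gather*}
E_{m-1}(v_n^+|_Z)-E_{m-1}(v_n^-|_Z)=\sum_{j=1}^{m-1}\frac{y_n}j+O(\delta_n).
\end{gather*}
Subtracting this from \eqref{eq:energy}, we obtain
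\begin{gather}
I(v_n^+)-I(v_n^-)=\frac{y_n}m+O(\delta_n).\label{eq:increment}
\end{gather}

If $n<n'$ are consecutive resonant indices, then $|v_{n'}^--v_n^+|\le C\sum_{l=n}^{n'}\delta_l$ by Proposition \ref{th:step}. If $n$ is the first resonant index, then $v_n^-=\log\|\cdot\|+O(1)$. So by \eqref{eq:Lipschitz} and \eqref{eq:increment},
\begin{gather}
I(v_n^+)\le\frac{Y(\theta)}m+C\quad\text{for every resonant }n.\label{eq:total}
\end{gather}

Choose a resonant $n$ such that the sum of $y_l$ over the resonant $l>n$ is at most $1$. By Proposition \ref{th:step} and \eqref{eq:tail}, $-\log r(P_b)\le v_n^+(b)+C$ for all $b$. By \eqref{eq:average}, \eqref{eq:total} and the continuity of $v_n^+$, there is $b$ with $b_1=1$, with no zero coordinate, and with $v_n^+(b)\le Y(\theta)/m+C$. Then $P_b$ has degree $d$, $\varrho(P_b)\le1$, and $\log r(P_b)\ge-Y(\theta)/m-C$.
\end{proof}

\begin{remark}
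Summing \eqref{eq:energy} in place of \eqref{eq:increment} gives, for every Brjuno number $\theta$,
\begin{gather*}
\log d_\infty\bigl(\{b:r(P_b)\ge1\}\bigr)=-\frac1{d-1}\Bigl(1+\frac12+\cdots+\frac1{d-1}\Bigr)Y(\theta)+O(1).
\end{gather*}
\end{remark}

\section{Small cycles at Cremer points of polynomials}\label{sec:cycles}

A fixed point \emph{has small cycles} if each of its neighborhoods contains a whole periodic orbit other than the point itself. Yoccoz \cite{Yoccoz95} proved this for the Cremer fixed points of quadratic polynomials, and small periodic points are constructed in \cite{DLZ26} for the polynomials of Zakeri type studied there. P\'erez-Marco \cite{PM93} proved that a non-linearizable germ $\lambda z+O(z^2)$ has small cycles whenever
\begin{gather}
\sum_{n\ge1}\frac{\log\log q_{n+1}}{q_n}<+\infty,\label{eq:PM}
\end{gather}
and that for every other $\theta$ some non-linearizable germ has none. See \cite[\S11]{Milnor06} for the question whether such examples can be rational. Lemma \ref{th:valence} shows that they cannot be polynomials.

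\begin{theorem}
Every Cremer fixed point of a polynomial of degree more than one has small cycles.
\end{theorem}

\begin{proof}
We may assume that the polynomial is $P_b$, normalized as in Section \ref{sec:upper}, and that the Cremer point is $0$. If $(y_n)$ is bounded, then \eqref{eq:PM} holds and P\'erez-Marco's theorem applies.

Otherwise, let $n\to\infty$ along a sequence on which $y_n\to\infty$. These $n$ are eventually resonant, and we use the notation of the proof of Proposition \ref{th:step}\,(iii) with $N=m$. By \eqref{eq:rho}, \eqref{eq:before} and \eqref{eq:size}, $\log\rho_+\le-y_n/m+C\delta_n$, so $\rho_+\to0$.

The last sum in \eqref{eq:F} is a function of $w^q$. So, uniformly on $\bD(\rho_+e^{3/q})$,
\begin{gather*}
\frac{F(w)}{q\,\mu(\rho_+)}=T_n\bigl((w/\rho_+)^q\bigr)+o(1).
\end{gather*}
Here $T_n$ is holomorphic and bounded by $C$ on $\bD(e^3)$, $T_n(0)=0$, and one of its Taylor coefficients of order at most $m$ has modulus $1$. Along a subsequence, $T_n$ converges to some $T\not\equiv0$ with $T(0)=0$. Choose $s\in(0,1)$ such that $T$ has no zero of modulus $s$. By Rouch\'e's theorem, $F$ has a zero $w_n$ in $\bD(s^{1/q}\rho_+)$ for large $n$, and $w_n\ne0$ since $F(0)=2\pi i\omega$.

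The point $S(w_n)\ne0$ is then periodic. Its orbit lies in $S(\bD(2\rho_+))$, which is contained in $\bD(2\rho_+)$ by Schwarz's lemma.
\end{proof}

\end{document}
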